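\documentclass[11pt,oneside,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\di}{\,\mathrm d}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\bv}{\boldsymbol v}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\left\langle #1\right\rangle_s}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\mean}{mean}

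\title[Landau damping around self-gravitating galaxies]{Linear Landau damping around compactly supported self-gravitating galaxies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider radial perturbations of compactly supported isotropic steady states of the gravitational Vlasov--Poisson system, without external potential or smallness assumption. We prove that the polytropes with exponent close to $7/2$ are linearly damped: the Antonov operator has purely absolutely continuous spectrum, and the gravitational field of every perturbation converges. We also show that an arbitrarily faint halo of finite radius makes any sufficiently regular steady state damped. Both results come from a virial identity, which gives an explicit sufficient condition for the absence of oscillating modes.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we ask whether a galaxy of finite size, held together by its own gravity alone, can relax after a small radial perturbation. We work with the linearized Vlasov--Poisson equation, where the question is whether the Antonov operator can be free of eigenvalues, both in the gaps of its essential spectrum and embedded in it. We give two affirmative answers.

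The first concerns a classical family. The isotropic polytropes whose exponent is close enough to $7/2$ are damped, see Theorem~\ref{thm:poly}. This is deduced from a general criterion, which is an inequality between explicit functions of the radius.

The second concerns general isotropic steady states, including those that oscillate. All their modes disappear when a faint halo is added, see Theorem~\ref{thm:halo}. As a consequence, damped steady states are dense. To our knowledge, damping had not been proved for any compactly supported steady state without an external potential.

\medskip

The system under consideration is
\begin{equation}\label{eq:VP}
\partial_t f+\bv\cdot\nabla_{\bx}f-\nabla_{\bx}U_f\cdot\nabla_{\bv}f=0,\qquad U_f=-|\cdot|^{-1}*\int_{\R^3}f\di\bv ,
\end{equation}
for a density $f(t,\bx,\bv)$ on $\R^3\times\R^3$. An isotropic steady state has the form $f_0=\phi(E)$, with $E=|\bv|^2/2+U(\bx)$. We add a constant to its potential so that $U(0)=0$. The profile $\phi$ then determines $U$ as the radial solution of
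\begin{equation}\label{eq:steady}
\Delta U=4\pi\rho,\qquad \rho=\Phi(U),\qquad \Phi(h):=4\pi\sqrt2\int_0^\infty\phi(h+e)\sqrt e\di e .
\end{equation}
The best known examples with compact support are the polytropes $\phi=C(E_0-E)_+^k$ with $0<k<7/2$ and the King models $\phi=C(e^{E_0-E}-1)_+$. The exponent $k=7/2$ gives the Plummer sphere, whose radius is infinite \cite{BT}.

\medskip

Decreasing profiles are linearly stable \cite{Antonov,KS} and orbitally stable \cite{LMR}. Lynden-Bell \cite{LB} proposed that their perturbations are moreover damped, as they are in a homogeneous plasma \cite{MV}. Mathur \cite{Mathur} pointed out that undamped modes may exist in the gaps of the essential spectrum. His method was made rigorous by Had\v zi\'c, Rein and Straub \cite{HRS} and by Kunze \cite{Kunze}. Moreno, Rioseco and Van Den Bosch \cite{MRV} identified the absolutely continuous spectrum for isotropic steady states and bounded the number of eigenvalues in the first gap. Their work, which is our starting point, does not exclude embedded eigenvalues or singular continuous spectrum.

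Simulations of polytropes show persistent oscillations for small $k$ and damping for larger $k$ \cite{RR,Straub}. Proofs of damping have so far needed a dominant central point mass. Had\v zi\'c, Rein, Schrecker and Straub \cite{HRSS} proved time-averaged damping for shells of small mass around it, and Had\v zi\'c and Schrecker \cite{HS} obtained decay rates for such shells. In both papers the small mass is what rules out embedded eigenvalues. In plane symmetry, Weder \cite{Weder} proved damping for data in the absolutely continuous subspace.

\subsection{The linearized Vlasov--Poisson system}

Our steady states satisfy the following conditions. They hold for the polytropes with $3<k<7/2$.

\begin{assumption}\label{ass}\
\begin{enumerate}
\item\label{ass:1} There is $E_0>0$ such that $\phi'<0$ on $[0,E_0)$ and $\phi=0$ on $[E_0,\infty)$. The function $g:=|\phi'|^{1/2}$ belongs to $C^{1,\delta}([0,\infty))$ for some $\delta\in(0,1]$.
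\item\label{ass:2} The potential $U$ reaches the cutoff energy $E_0$ at a finite radius $R$.
\end{enumerate}
\end{assumption}

We write $M$ for the total mass and $E_\infty=E_0+M/R$ for the limit of $U$ at infinity. Let $L^2_{\rm rad}$ be the space of rotation invariant, square integrable functions on $\{E<E_0\}$. The transport operator $\cL=\bv\cdot\nabla_{\bx}-\nabla U\cdot\nabla_{\bv}$ is defined on $L^2_{\rm rad}$ through the characteristic flow, and it is skew-adjoint. For a perturbation $f=f_0+g(E)u$, the linearization of \eqref{eq:VP} reads
\begin{equation}\label{eq:lin}
\partial_tu=-\cL(1-K)u,\qquad Ku:=-g\,U_{gu}.
\end{equation}
Since $\cL K$ is bounded, \eqref{eq:lin} is well posed in $L^2_{\rm rad}$. The part of $u$ that is odd in $\bv$ solves $\partial_t^2u+\cA u=0$. Here the \emph{Antonov operator} $\cA$ is the self-adjoint operator on odd functions in $L^2_{\rm rad}$ whose quadratic form is
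\begin{equation}\label{eq:form}
\|\cL u\|^2-\langle\cL u,K\cL u\rangle=\|\cL u\|^2-\frac1{4\pi}\|\nabla U_{g\cL u}\|_{L^2(\R^3)}^2 .
\end{equation}
We call $f_0$ \emph{damped} if the spectrum of $\cA$ is purely absolutely continuous. The name is justified by the following standard consequence.

\begin{proposition}\label{prop:decay}
Let $f_0$ satisfy Assumption~\ref{ass} and be damped. For every solution $u$ of \eqref{eq:lin} in $L^2_{\rm rad}$ there is a stationary solution $u_\infty$ such that, as $t\to\pm\infty$,
\[
u(t)\rightharpoonup u_\infty\ \text{ in }L^2_{\rm rad},\qquad \|\nabla U_{gu(t)}-\nabla U_{gu_\infty}\|_{L^2(\R^3)}\to0 .
\]
\end{proposition}

\subsection{Classical mechanics in terms of the turning points}

Following H\'enon \cite{Henon}, we use the variable $s=r^2=|\bx|^2$ and the function $W(s)=sU(s)$. From now on, radial functions are functions of $s$, and a prime on them denotes $\mathrm d/\mathrm ds$. If $M(r)$ is the mass inside radius $r$, the circular and epicyclic frequencies are given by
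\[
\Omega^2=M(r)/r^3=2U',\qquad \kappa^2=4\pi\rho+\Omega^2=4W''.
\]
Let $\ell=|\bx\wedge\bv|^2/2$. Along a trajectory,
\begin{equation}\label{eq:motion}
\dot s^2=8\big(Es-W(s)-\ell\big),\qquad \frac{\mathrm d^3s}{\mathrm dt^3}=-\kappa^2\dot s .
\end{equation}
Since $W$ is strictly convex, the bound orbits that are neither circular nor radial are in bijection with their turning points in the variable $s$, that is, with the points of
\[
\cO=\{(a,b):0<a<b<\infty\}.
\]
In terms of divided differences, $E=W[a,b]$ and $\ell=aE-W(a)=bE-W(b)$. The speed $P:=|\dot s|$ satisfies
\begin{equation}\label{eq:nu}
P^2=(s-a)(b-s)\,\nu^2,\qquad \nu^2(a,s,b):=8W[a,s,b]=\mean\kappa^2 .
\end{equation}
Here $\mean h$ is the average of $h(\lambda_1a+\lambda_2s+\lambda_3b)$ over the simplex $\lambda_i\ge0$, $\sum\lambda_i=1$. If we write $s=\frac{a+b}2-\frac{b-a}2\cos\vartheta$, then $\dot\vartheta=\nu$, and the radial period is
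\[
T(a,b)=2\int_0^\pi\frac{\mathrm d\vartheta}{\nu}.
\]

The key operation in this paper is the simultaneous dilation of $a$, $s$ and $b$, generated by $X=a\partial_a+s\partial_s+b\partial_b$. It maps orbits to orbits, and it also maps spheres to spheres. The first property makes it compatible with the transport operator, and the second with the Poisson equation. We define
\[
\gamma=-X\log\nu,\qquad \gamma_0(a,b)=\min_{a\le s\le b}\gamma(a,s,b),
\]
and we write $\nu_a,\gamma_a$ and $\nu_b,\gamma_b$ for the values of $\nu,\gamma$ at $s=a$ and $s=b$. The function $\gamma$ is positive (Lemma~\ref{lem:gamma}), so dilated orbits are slower. The way in which the dilation changes the number of stars is measured by
\[
\beta(a,b)=2\gamma_a+2\gamma_b-\frac{\phi''(E)}{\phi'(E)}\,XE\qquad(E<E_0).
\]
Finally, let $v_r=\bv\cdot\bx/r$. For $0<s<R^2$ we use the probability average over the orbits through $s$,
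\[
\av F=\frac1{\rho(s)}\int_{\R^3}F\,|\phi'(E)|\,v_r^2\di\bv .
\]

\subsection{Main results}

\begin{theorem}\label{thm:poly}
There is $k_*<7/2$ such that every isotropic polytrope with exponent $k\in(k_*,7/2)$ is damped.
\end{theorem}

This confirms the damping suggested by \cite{RR,Straub} at the upper end of the range of exponents. We prove it by checking the following criterion.

\begin{theorem}\label{thm:crit}
A steady state satisfying Assumption~\ref{ass} is damped if
\begin{equation}\label{eq:crit}
\Lambda(s):=\frac{4\pi\rho(s)}{6\,\kappa^2(s)}\av{\frac{(\beta+\gamma_0-1)^2}{2\gamma_0}}<1\qquad\text{for all }s\in(0,R^2).
\end{equation}
\end{theorem}

The criterion treats gap, embedded and threshold eigenvalues at once, and it involves no resonant denominators. The next result does not need it.

\begin{theorem}\label{thm:halo}
Let $\phi$ satisfy Assumption~\ref{ass}, put $E_1=E_\infty-M/(6R)$, and fix $E_2\in(E_1,E_\infty)$. There is $\eta>0$ with the following property. Suppose that $\tilde\phi$ satisfies Point~\eqref{ass:1} of Assumption~\ref{ass} with a cutoff energy in $[E_1,E_2]$, and that $\|\tilde g-g\|_{C^1}<\eta$. Then the steady state with profile $\tilde\phi$ has compact support and is damped.
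\end{theorem}

In other words, the new steady state consists of a core close to $f_0$ and a faint halo that extends to about six core radii or more. The conclusion is stable under further small changes of the profile.

\begin{corollary}\label{cor:dense}
Let $f_0\neq0$ be a compactly supported isotropic steady state with a continuous, nonincreasing profile, for instance a King model or a polytrope with $0<k<7/2$. Then $f_0$ is the uniform limit of damped isotropic steady states with smooth profiles and uniformly bounded supports.
\end{corollary}

All these results are linear and concern radial perturbations. We obtain no decay rate, and our value of $k_*$ is not explicit. The simulations suggest a much larger range of damped polytropes than we can reach.

Several tools are borrowed. Our proof of the virial identity follows Weidmann's argument for Schr\"odinger operators \cite{Weidmann}. The singular continuous spectrum is excluded by Mourre's method \cite{Mourre,ABG}, which was applied to inviscid damping in \cite{GNRS}. The mechanism behind Theorem~\ref{thm:halo} is the Fermi golden rule, in which a mode is destroyed by resonance with a continuum. What appears to be new is the dilation $X$ and the positivity that it produces.

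\subsection{Outline of the paper}
Section~\ref{sec:prelim} rewrites $\cA$ in the variables $(a,b,\vartheta)$ and proves Proposition~\ref{prop:decay}. Section~\ref{sec:ess} introduces the dilation group and reduces damping to the absence of eigenvalues. Section~\ref{sec:EV} contains the virial identity and the proofs of Theorems~\ref{thm:crit} and~\ref{thm:halo} and of Corollary~\ref{cor:dense}. Section~\ref{sec:poly} verifies \eqref{eq:crit} for the polytropes.

\section{Preliminaries}\label{sec:prelim}

Assumption~\ref{ass} is in force in Sections~\ref{sec:prelim}--\ref{sec:EV}. We write $F_1\asymp F_2$ if $F_1/F_2$ lies between two positive constants.

Since $\phi\in C^2$, one integration by parts in \eqref{eq:steady} shows that $\Phi\in C^3$. The relations
\[
2U'(s)=\Omega^2(s)=4\pi\int_0^1\Phi\big(U(\lambda^2s)\big)\lambda^2\di\lambda
\]
then show that $\rho$, $\Omega^2$ and $\kappa^2$ belong to $C^3([0,\infty))$. They also give $\rho'\le0$, $\rho'(0)<0$ and $(\Omega^2)'<0$. For $s\ge R^2$ we have $\kappa^2=Ms^{-3/2}$. Hence $(\kappa^2)'<0$ everywhere, and
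\begin{equation}\label{eq:alpha}
\alpha(s):=-s(\kappa^2)'/\kappa^2\asymp\min(s,1).
\end{equation}
In particular, $\partial_aT>0$ and $\partial_bT>0$.

\begin{lemma}\label{lem:gamma}\
\begin{enumerate}
\item\label{it:gamma1} We have $\gamma\asymp\min(b,1)$, with constants that depend only on those in \eqref{eq:alpha}.
\item\label{it:gamma2} The functions $X^j\log\nu$ for $j=1,2$ and $P\partial_sX^j\log\nu$ for $j=0,1,2$ are bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $2\gamma=\mean(\alpha\kappa^2)/\mean\kappa^2$, which gives the upper bound in \eqref{it:gamma1}. By \eqref{eq:alpha}, $\kappa^2\asymp\kappa^2(0)$ on $[0,2]$. This gives the lower bound for $b\le2$, because the point $s'=\lambda_1a+\lambda_2s+\lambda_3b$ has mean at least $b/3$.

Let $b\ge2$. The law of $s'$ has a tent-shaped, hence concave, density $\pi_0$ on $[a,b]$. For $s'\in[a,\frac12]$, concavity gives $\pi_0(s'+\frac12)\ge\frac23\pi_0(s')$. So the region $s'\ge\frac12$ carries a fixed fraction of $\mean\kappa^2$, and $\alpha$ is bounded below there.

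For \eqref{it:gamma2}, note that $X^j\nu^2=\mean h$ with $h=(s\partial_s)^j\kappa^2$, and that $|h|+(1+s)|h'|\le C\kappa^2$ for $j\le2$. Since $\lambda_2(1+s)\le1+s'$, we obtain $|X^j\nu^2|+(1+s)|\partial_sX^j\nu^2|\le C\nu^2$. It remains to use $P^2\le8E_\infty s$.
\end{proof}

We now change variables. From $\partial_a\ell=b\,\partial_aE$, $\partial_b\ell=a\,\partial_bE$, $\partial_aE=\nu_a^2/8$ and $\partial_bE=\nu_b^2/8$ we get
\[
\mathrm dE\di\ell=J\di a\di b,\qquad J=(b-a)\nu_a^2\nu_b^2/64 .
\]
An odd function is determined by its values on the outgoing halves of the orbits. On these we use the measure
\[
\mathrm d\Gamma=\mathrm da\di b\di t,\qquad \mathrm dt=\mathrm d\vartheta/\nu=\mathrm ds/P ,
\]
and a dot denotes $\nu\partial_\vartheta=P\partial_s$. Let $\cH=L^2(\cO\times(0,\pi),\mathrm d\Gamma)$. Let $\cQ$ be the space of those $q\in\cH$ for which $\dot q\in\cH$ and $q$ vanishes at $\vartheta=0,\pi$. The phase space measure is $8\pi^2\di t\di E\di\ell$. Hence $u\mapsto q=4\pi J^{1/2}u$ maps the odd functions in $L^2_{\rm rad}$ unitarily onto the functions in $\cH$ supported in $\{E<E_0\}$.

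Put $G=g(E)J^{1/2}$. We write $\int_s$ for the integral over $\{a<s<b\}$ with respect to $\mathrm da\di b$, where $q$ is evaluated at the point $s$ of each orbit. Define
\[
j(s)=\int_sGq,\qquad y(s)=8\pi^2s^{-3/2}j(s).
\]
The density of $g\cL u$ is the divergence of $\int\bv\,gu\di\bv$. Therefore $\partial_rU_{g\cL u}=4\pi\int v_r\,gu\di\bv=4\pi j/s$, and \eqref{eq:form} becomes
\begin{equation}\label{eq:forms}
\fa(q)=\int|\dot q|^2\di\Gamma-\fb(q),\qquad \fb(q)=8\pi^2\int_0^\infty|j|^2s^{-3/2}\di s .
\end{equation}
The same change of variables gives, for $F=F(a,s,b)$,
\begin{equation}\label{eq:avg}
8\pi^2s^{-3/2}\int_sF\,G^2P=4\pi\rho(s)\av F .
\end{equation}

\begin{lemma}\label{lem:j}
Let $F$ be a bounded function on $\cO$ supported in $\{b\le b_1\}$, and let $j_F(s)=\int_sFJ^{1/2}q$. Then
\begin{align*}
\int_0^\infty|j_F|^2s^{-3/2}\di s&\le C\|F\|_\infty^2\int\gamma|q|^2\di\Gamma,\\
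\int_0^\infty|j_F'|^2s^{-1/2}\di s&\le C\|F\|_\infty^2\int\gamma|\dot q|^2\di\Gamma ,
\end{align*}
where in the second inequality $q$ vanishes at $\vartheta=0,\pi$. A sequence $j_F$ for which the last right-hand side is bounded has a subsequence that converges uniformly and in $L^2(s^{-3/2}\di s)$.
\end{lemma}

\begin{proof}
On $\{b\le b_1\}$ we have $J\le C\gamma$ and $P^2\asymp(s-a)(b-s)$. On this set, therefore,
\[
\int_s\frac{JP}\gamma\le Cs^{3/2},\qquad\int_s\frac J{\gamma P}\le Cs^{1/2}.
\]
The boundary conditions give $j_F(0)=0$ and $j_F'=\int_sFJ^{1/2}\dot q/P$. Both inequalities now follow from the Cauchy--Schwarz inequality and the identity $\int\!\mathrm ds\int_sh/P=\int h\di\Gamma$. The second one gives equicontinuity and $|j_F|\le Cs^{3/4}$. The last claim follows from the Arzel\`a--Ascoli theorem and dominated convergence.
\end{proof}

Thus $\fb$ is bounded on $\cH$, and $\fa$ is closed on $\cQ$. The associated operator is
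\[
Hq=-\ddot q-GPy .
\]
It is the direct sum of $\cA$ and of the free operator on the unpopulated orbits $\{E\ge E_0\}$. We keep these orbits because the dilation does not preserve $\{E<E_0\}$.

The next lemma is Antonov's bound \cite{Antonov,KS} in our variables.

\begin{lemma}\label{lem:Antonov}
On each orbit, every $q$ vanishing at $\vartheta=0,\pi$ satisfies
\begin{equation}\label{eq:Hardy}
\int|\dot q|^2\di t\ge\int\kappa^2|q|^2\di t .
\end{equation}
Moreover, $\fb(q)\le\int_{\{E<E_0\}}4\pi\rho|q|^2\di\Gamma$. Hence $H\ge0$ and $\cA\ge M/R^3$.
\end{lemma}

\begin{proof}
By \eqref{eq:motion}, $P$ is a positive solution of $\ddot P+\kappa^2P=0$ that vanishes at the turning points. So it is the Dirichlet ground state, and \eqref{eq:Hardy} follows. The bound on $\fb$ is the Cauchy--Schwarz inequality together with \eqref{eq:avg} for $F=1$. Finally, $\kappa^2-4\pi\rho=\Omega^2$ is positive, and it is at least $M/R^3$ for $s\le R^2$.
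\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
Let $\Pi$ be the orthogonal projection onto $\ker\cL$. The periods are bounded on $\{E<E_0\}$, so $\cL$ maps the odd functions in its domain onto the even functions orthogonal to $\ker\cL$. The form \eqref{eq:form} is coercive by Lemmas~\ref{lem:j} and~\ref{lem:Antonov}. By the Lax--Milgram theorem there is an odd $h_\infty$ such that $u_\infty=\Pi u(0)+\cL h_\infty$ satisfies $\cL(1-K)u_\infty=0$.

Write $u(0)-u_\infty=-\cL h_0+h_1$ with $h_0,h_1$ odd. Then
\[
u(t)-u_\infty=-\cL h(t)+\partial_th(t),\qquad h(t)=\cos(t\sqrt{\cA})h_0+\cA^{-1/2}\sin(t\sqrt{\cA})h_1 .
\]
By the Riemann--Lebesgue lemma, $e^{it\sqrt{\cA}}\to0$ weakly. As $\cL\cA^{-1/2}$ is bounded, we get $u(t)\rightharpoonup u_\infty$. The map $u\mapsto\nabla U_{gu}$ is compact into $L^2(\R^3)$, which gives the second claim.
\end{proof}

\section{Essential spectrum}\label{sec:ess}

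For a function $F$ of $(a,b,\vartheta)$ and $\lambda>0$, let $F_\lambda(a,b,\vartheta)=F(\lambda a,\lambda b,\vartheta)$. Define $D_\lambda q=\lambda q_\lambda$. Since $\gamma$ is bounded, $D_\lambda$ is a strongly continuous group on $\cH$ and on $\cQ$. Let $\fm(q)=\|q\|_{\cH}^2$, and put $\fm_\lambda(q)=\fm(D_\lambda^{-1}q)$ and $\fa_\lambda(q)=\fa(D_\lambda^{-1}q)$.

\begin{lemma}\label{lem:dil}
Near $\lambda=1$, the maps $\lambda\mapsto\fm_\lambda$ and $\lambda\mapsto\fa_\lambda$ are of class $C^{1,\delta}$ in the norm of bounded forms on $\cQ$. Their derivatives at $\lambda=1$ are
\[
\fm'(q)=\int\gamma|q|^2\di\Gamma,\qquad
\fa'(q)=-\int\gamma|\dot q|^2\di\Gamma+\re\int_0^\infty\bar y\Big(\int_s(\beta-\tfrac52)Gq\Big)\di s .
\]
Here $\beta G/J^{1/2}$, extended by zero to $\{E\ge E_0\}$, is bounded.
\end{lemma}

\begin{proof}
A change of variables gives $\fm_\lambda(q)=\int|q|^2\nu_\lambda^{-1}\di a\di b\di\vartheta$ and
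\[
\fa_\lambda(q)=\int\nu_\lambda|\partial_\vartheta q|^2\di a\di b\di\vartheta-8\pi^2\lambda^{3/2}\int_0^\infty\Big|\int_sG_\lambda q\Big|^2s^{-3/2}\di s .
\]
By Lemma~\ref{lem:gamma}, the ratio $\nu_\lambda/\nu$ is a $C^{1,1}$ function of $\lambda$ with values in $L^\infty$. The function $G_\lambda/J^{1/2}=g(E_\lambda)(J_\lambda/J)^{1/2}$ is supported in a fixed bounded set and is $C^{1,\delta}$ with values in $L^\infty$. So Lemma~\ref{lem:j} gives the stated regularity.

We have $X\nu=-\gamma\nu$ and $X\log J=1-2\gamma_a-2\gamma_b$, hence $2XG=(1-\beta)G$. The factor $\lambda^{3/2}$ contributes a further $\frac32\fb(q)$, and the formulas follow.
\end{proof}

We use Mourre's theorem in the following form \cite[Sections 7.2 and 7.4]{ABG}. Let $H\ge0$ and $\mathcal S$ be self-adjoint, and suppose that $\tau\mapsto e^{i\tau\mathcal S}(H+1)^{-1}e^{-i\tau\mathcal S}$ is of class $C^{1,\delta}$ in norm. (This implies that $H$ is of class $C^{1,1}(\mathcal S)$ in the sense of \cite{ABG}.) If, for a bounded open interval $I$,
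\begin{equation}\label{eq:Mourre}
1_I(H)[H,i\mathcal S]1_I(H)\ge c\,1_I(H)+\text{compact},\qquad c>0,
\end{equation}
then $H$ has no singular continuous spectrum in $I$.

\begin{proposition}\label{prop:sc}
The operator $H$ has no singular continuous spectrum. In particular, $f_0$ is damped if and only if $\cA$ has no eigenvalue.
\end{proposition}

\begin{proof}
Let $Z_\lambda=(\nu_\lambda/\nu)^{1/2}$. Then $Z_\lambda^{-1}D_\lambda$ is a unitary group on $\cH$, which we write as $e^{i\tau\mathcal S}$ with $\lambda=e^\tau$. The operator $e^{i\tau\mathcal S}He^{-i\tau\mathcal S}$ has the form $q\mapsto\fa_\lambda(Z_\lambda q)$ on $\cQ$. By Lemma~\ref{lem:gamma}\eqref{it:gamma2}, multiplication by $\gamma$ is bounded on $\cQ$, and multiplication by $Z_\lambda$ is a $C^{1,1}$ family of bounded operators on $\cQ$. By Lemma~\ref{lem:dil}, the form, and hence the resolvent, is $C^{1,\delta}$ in $\tau$. Since $\partial_\lambda Z_\lambda=-\gamma/2$ at $\lambda=1$, the commutator $[H,i\mathcal S]$ is the form
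\[
\fc(q)=-\fa'(q)+\re\fa(q,\gamma q).
\]

Fix $\sigma>0$ that is not an integer multiple of $\kappa(0)$. If \eqref{eq:Mourre} fails on every interval around $\sigma^2$, there are unit vectors $q_i\rightharpoonup0$ with $(H-\sigma^2)q_i\to0$ and $\limsup\fc(q_i)\le0$. They are bounded in $\cQ$, so $\fb(q_i)\to0$ by Lemma~\ref{lem:j}. The term containing $y$ in $\fa'(q_i)$ therefore tends to zero, and
\[
\fc(q_i)\ge\sigma^2\int\gamma|q_i|^2\di\Gamma+o(1).
\]
We also have $-\ddot q_i-\sigma^2q_i\to0$ in $\cH$. On each orbit, the Dirichlet operator $-\partial_t^2$ has the eigenvalues $(2\pi l/T)^2$, $l\ge1$, and $2\pi/T\to\kappa(0)$ as $b\to0$. For small $\epsilon$, these eigenvalues stay uniformly away from $\sigma^2$ on $\{b<\epsilon\}$. Hence $1_{\{b<\epsilon\}}q_i\to0$. Since $\gamma$ is bounded below on $\{b\ge\epsilon\}$, we get $\liminf\fc(q_i)>0$, a contradiction.

So \eqref{eq:Mourre} holds near every point outside a closed countable set. Such a set supports no continuous measure.
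\end{proof}

\section{Eigenvalues}\label{sec:EV}

Eigenfunctions of $\cA$ are eigenfunctions of $H$ supported in $\{E<E_0\}$, and we may take them real.

\begin{proposition}[Virial identity]\label{prop:virial}
If $Hq=\sigma^2q$ and $q$ is real, then
\begin{equation}\label{eq:virial}
\int\gamma\,(\dot q^2+\sigma^2q^2)\di\Gamma=\int_0^\infty y\Big(\int_s(\beta-\tfrac52)Gq\Big)\di s .
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathfrak t_\lambda=\fa_\lambda-\sigma^2\fm_\lambda$. Since $q$ is an eigenfunction,
\[
\mathfrak t_1(D_\lambda q,q)=0,\qquad \mathfrak t_\lambda(D_\lambda q,q)=\mathfrak t_1(q,D_\lambda^{-1}q)=0 .
\]
Subtract these identities, divide by $\lambda-1$, and let $\lambda\to1$. We have $D_\lambda q\to q$ in $\cQ$, so Lemma~\ref{lem:dil} gives $\fa'(q)=\sigma^2\fm'(q)$. This is \eqref{eq:virial}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Let $\cA q=\sigma^2q$. The function $\gamma_0$ is bounded and constant on each orbit, so we may test the equation with $\gamma_0q$. This gives
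\[
\int\gamma_0(\dot q^2-\sigma^2q^2)\di\Gamma=\int_0^\infty y\Big(\int_s\gamma_0Gq\Big)\di s .
\]
Adding \eqref{eq:virial}, we obtain
\begin{equation}\label{eq:sum}
\int\big((\gamma+\gamma_0)\dot q^2+\sigma^2(\gamma-\gamma_0)q^2\big)\di\Gamma=8\pi^2\int_0^{R^2}\big(j\,\tilde\jmath-\tfrac32j^2\big)s^{-3/2}\di s ,
\end{equation}
where $\tilde\jmath(s)=\int_s(\beta+\gamma_0-1)Gq$.

Put $e(s)=\int_s2\gamma_0q^2/P$. By $\gamma\ge\gamma_0$ and \eqref{eq:Hardy}, the left-hand side of \eqref{eq:sum} is at least $\int\kappa^2e\di s$. On the right-hand side we use $j\tilde\jmath-\frac32j^2\le\frac16\tilde\jmath^{\,2}$. The Cauchy--Schwarz inequality and \eqref{eq:avg} give
\[
\frac{8\pi^2}{6}s^{-3/2}\,\tilde\jmath^{\,2}\le\frac{4\pi\rho}{6}\av{\frac{(\beta+\gamma_0-1)^2}{2\gamma_0}}e=\Lambda\kappa^2e .
\]
Hence $\int_0^{R^2}(1-\Lambda)\kappa^2e\di s\le0$, and $e=0$ almost everywhere on $(0,R^2)$. All orbits with $E<E_0$ lie in $\{s<R^2\}$, so $q=0$. Proposition~\ref{prop:sc} completes the proof.
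\end{proof}

We turn to the halo. The idea is that a mode must exchange no energy with resonant stars. Resonant halo stars have their apocenter outside the core, while their pericenters sweep through all of it. This leads to a Volterra equation.

\begin{proof}[Proof of Theorem~\ref{thm:halo}]
Consider profiles $\phi_i$ satisfying Point~\eqref{ass:1}, with cutoff energies in $[E_1,E_2]$ and $g_i\to g$ in $C^1$. Then $\Phi_i\to\Phi$ in $C^3$, and $U_i\to U$ and $\kappa_i^2\to\kappa^2$ in $C^1$ on bounded intervals. Choose $b_1$ with $U(b_1)>E_2$. For large $i$, the new steady states are supported in $\{s<b_1\}$, so they satisfy Assumption~\ref{ass}. On $\{b\le b_1\}$ we have $\gamma_i\asymp b$ and $|\beta_iG_i|\le CJ_i^{1/2}$, and Lemma~\ref{lem:j} holds, all uniformly in $i$.

By Proposition~\ref{prop:sc}, it is enough to reach a contradiction from $\cA_iq_i=\sigma_i^2q_i$ with $q_i\ne0$ and $\sigma_i>0$. By \eqref{eq:virial}, $y_i\neq0$, and we normalize $\fb_i(q_i)=1$.

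\medskip
\noindent\textbf{Compactness.}
By \eqref{eq:virial}, Lemma~\ref{lem:j} and the Poincar\'e inequality on each orbit,
\[
\int b\,(\dot q_i^2+\sigma_i^2q_i^2)\di\Gamma_i\le C\Big(\int b\,q_i^2\di\Gamma_i\Big)^{1/2}\le C\Big(\int b\,\dot q_i^2\di\Gamma_i\Big)^{1/2}.
\]
So all these integrals are bounded. Lemma~\ref{lem:j} also gives $1\le C\int b\,q_i^2\di\Gamma_i$, so $\sigma_i$ is bounded. Along a subsequence, $\sigma_i\to\sigma$, and $q_i$ and $\partial_\vartheta q_i$ converge weakly to $q$ and $\partial_\vartheta q$ in $L^2(b\di a\di b\di\vartheta)$ on $\{b\le b_1\}$.

Since $G_i/J^{1/2}\to G/J^{1/2}$ uniformly, Lemma~\ref{lem:j} shows that $j_i\to j=\int_sGq$ uniformly and that $\fb(q)=1$. The limit $y$ is continuous on $(0,\infty)$, and it vanishes for $s\ge R^2$. Passing to the limit in the weak formulation gives
\begin{equation}\label{eq:orbit}
-\ddot q-\sigma^2q=GPy
\end{equation}
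on almost every orbit with $b\le b_1$, with Dirichlet conditions.

\medskip
\noindent\textbf{A lower bound on the frequency.}
Suppose that $c:=M/R^3-\sigma^2>0$. By \eqref{eq:orbit} and \eqref{eq:Hardy}, almost every orbit with $E<E_0$ satisfies
\[
\int(4\pi\rho+c)\,q^2\di t\le\int Gqy\di s .
\]
Integrating over these orbits and using Lemma~\ref{lem:Antonov}, we find
\[
\int_{\{E<E_0\}}(4\pi\rho+c)\,q^2\di\Gamma\le\fb(q)\le\int_{\{E<E_0\}}4\pi\rho\,q^2\di\Gamma .
\]
The left-hand side is finite, so $q=0$ on $\{E<E_0\}$. This contradicts $\fb(q)=1$. Hence $2\pi/\sigma\le T_R:=2\pi(R^3/M)^{1/2}$.

\medskip
\noindent\textbf{A family of resonant orbits.}
Choose an integer $l$ with $T_*:=2\pi l/\sigma\in(T_R,2T_R]$. For $0\le a\le R^2$ we have $T(a,R^2)\le T(R^2,R^2)=T_R$. Moreover, $\partial_bT>0$, and $T(a,b)\to\infty$ as $b\to\infty$. So there is a $C^2$ function $b(a)>R^2$ on $[0,R^2]$ with $T(a,b(a))=T_*$.

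These orbits have energy $E<E_1$. Indeed, outside the core such an orbit is an arc of a Kepler ellipse with semi-major axis $\mathsf a=M/(2(E_\infty-E))$. If $E\ge E_1$, then $\mathsf a\ge3R$. The part of the ellipse with $r\ge\mathsf a$ takes at least half the Kepler period, so that $T_*\ge\frac12\,3^{3/2}\,T_R>2T_R$. This is impossible.

\medskip
\noindent\textbf{The resonance condition.}
Let $t_i(a,s,b)$ be the time of flight from $a$ to $s$ in the potential $U_i$, and put
\[
F_i(a,b)=\int_a^by_i(s)\sin\big(\sigma_it_i(a,s,b)\big)\di s .
\]
This is a continuous function on $\cO$. Multiplying the equation of $q_i$ by $\sin(\sigma_it)$ and integrating over half an orbit gives
\[
G_iF_i=-\dot q_i\big|_{s=b}\,\sin(\sigma_iT_i/2).
\]
Since $q_i$ and $\ddot q_i$ are square integrable, $\dot q_i|_{s=b}\in L^2_{\rm loc}(\cO)$. The function $\sin(\sigma_iT_i/2)$ is locally Lipschitz, and the inverse distance to a point is not locally square integrable in the plane. Therefore $F_i=0$ at every point where $G_i>0$ and $\sigma_iT_i=2\pi l$.

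Fix $a\in(0,R^2)$. There are points $b_i\to b(a)$ with $\sigma_iT_i(a,b_i)=2\pi l$. For large $i$ their energy is below $E_1$, so $G_i(a,b_i)>0$. Letting $i\to\infty$, we obtain
\begin{equation}\label{eq:Abel}
\int_a^{R^2}y(s)\sin\big(\sigma t(a,s,b(a))\big)\di s=0\qquad\text{for all }a\in(0,R^2).
\end{equation}

\medskip
\noindent\textbf{Inversion.}
By \eqref{eq:nu} and $b(a)>R^2$, we have $t(a,s,b(a))=(s-a)^{1/2}h_0(a,s)$, where $h_0$ is positive and $C^2$ on $\{0\le a\le s\le R^2\}$. The kernel in \eqref{eq:Abel} is therefore $(s-a)^{1/2}h_1(a,s)$, with $h_1\in C^2$ and $h_1(a,a)>0$. Write \eqref{eq:Abel} at $a'$, multiply by $(a'-a)^{-1/2}$, and integrate over $a<a'<R^2$. This gives $\int_a^{R^2}y(s)(s-a)h_2(a,s)\di s=0$, where
\[
h_2(a,s)=\int_0^1\Big(\frac{1-\lambda}{\lambda}\Big)^{1/2}h_1\big(a+\lambda(s-a),s\big)\di\lambda .
\]
Differentiating twice in $a$, we find
\[
h_2(a,a)\,y(a)+\int_a^{R^2}\big((s-a)\partial_a^2h_2-2\partial_ah_2\big)\,y(s)\di s=0 .
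\]
Since $h_2(a,a)>0$, Gr\"onwall's inequality gives $y=0$. This contradicts $\fb(q)=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
Let $E_0$ be the first zero of $\phi$. We can approximate $\phi$ uniformly by profiles $\int_E^\infty g^2$, with $g\in C^\infty$ positive on $[0,E_0)$ and zero afterwards. The potentials converge locally uniformly. Since $U$ exceeds $E_0$ at a finite radius, the approximations satisfy Assumption~\ref{ass}, and their masses and radii converge.

So it suffices to treat such a smooth $g$. Let $E_2=E_\infty-M/(7R)$. Take $h\in C^\infty$ positive on $[0,E_2)$ and zero afterwards, and put $\tilde g=(g^2+\epsilon^2h^2)^{1/2}$. This function is smooth, and on $[0,E_2)$
\[
\tilde g'=(g/\tilde g)\,g'+(\epsilon h/\tilde g)\,\epsilon h' .
\]
By Dini's theorem, $\tilde g\to g$ in $C^1$ as $\epsilon\to0$. Theorem~\ref{thm:halo} applies for small $\epsilon$, and the radius of the resulting steady state tends to $7R$.
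\end{proof}

\section{Calculation for polytropes}\label{sec:poly}

Rescaling a polytrope multiplies $\cA$ by a positive constant, up to unitary equivalence. We may therefore assume that $E_0=1$ and that $\psi=1-U$ solves
\[
\Delta\psi=-3\psi_+^n,\qquad\psi(0)=1,\qquad n=k+\tfrac32\in(\tfrac92,5].
\]
For an orbit through $s$ we write $1-E=\tau\psi(s)$ and $\mu=v_r/|\bv|$. Under $\av\cdot$, the pair $(\tau,\mu)$ has a density on $(0,1)\times(-1,1)$ proportional to
\begin{equation}\label{eq:law}
\tau^{k-1}(1-\tau)^{3/2}\mu^2 .
\end{equation}

For $n=5$ we have the Plummer sphere:
\[
\psi=\xi:=(1+s)^{-1/2},\qquad 4\pi\rho=3\xi^5,\qquad\kappa^2=(4+s)\xi^5 .
\]
Its radius is infinite. Nevertheless, $\gamma$, $\beta$ and $\Lambda$ are well defined, and \eqref{eq:alpha} and \eqref{eq:avg} hold. We write $\Lambda_n$ to show the dependence on $n$.

\begin{proposition}\label{prop:Plummer}
For all $s>0$ we have $\Lambda_5(s)\le1-\dfrac{0.03}{4+s}$.
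\end{proposition}

The proof compares each orbit with the radial orbit of the same energy. Let $\eps=1-E$, and define
\[
\alpha_0=\tfrac12(1-\eps)(2+\eps),\qquad\beta_0=\tfrac14(1-\eps)(15+13\eps).
\]
These turn out to be the values of $2\gamma_0$ and $\beta$ at $a=0$.

\begin{lemma}\label{lem:compare}
In the Plummer sphere, $\beta$ is bounded, and every orbit satisfies
\[
0\le\beta-\beta_0\le\tfrac72\,(2\gamma_0-\alpha_0).
\]
\end{lemma}

We derive the proposition and Theorem~\ref{thm:poly} from the lemma, and prove the lemma last.

\begin{proof}[Proof of Proposition~\ref{prop:Plummer}]
Put
\[
\Delta_0=2\gamma_0-\alpha_0,\qquad Y=\beta+\gamma_0,\qquad Y_0=\beta_0+\tfrac12\alpha_0=\tfrac14(17-3\eps-14\eps^2).
\]
The lemma gives $0\le Y-Y_0\le4\Delta_0$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:split}
\frac{(Y-1)^2}{\alpha_0+\Delta_0}\le\Theta(\eps)+4(Y-Y_0),\qquad\Theta:=\frac{(Y_0-1)^2}{\alpha_0}.
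\end{equation}

To average $Y$, we use \eqref{eq:avg} with $F=1$ and change variables:
\[
\frac{(\lambda s)^{3/2}\rho(\lambda s)}{2\pi}=\lambda^2\int_s(G^2P)(\lambda a,\lambda s,\lambda b).
\]
We have $X\log G^2=1-\beta$ and $X\log P=1-\gamma$, and both are bounded. Differentiating at $\lambda=1$ gives
\[
\av Y\le\av{\beta+\gamma}=\tfrac52-s\rho'/\rho=5-\tfrac52\xi^2 .
\]
Next, $\eps=\xi\tau$, and \eqref{eq:law} with $k=7/2$ gives
\[
\av\tau=\tfrac7{12},\qquad\av{\tau^2}=\tfrac38,\qquad\av{\tau^2/(1-\tau)}=\tfrac74 .
\]
Consequently,
\begin{equation}\label{eq:avY}
4\av{Y-Y_0}\le3+\tfrac74\xi-\tfrac{19}4\xi^2 .
\end{equation}

For the other term in \eqref{eq:split}, we use the partial fraction decomposition
\[
8\Theta=\frac{(13-3\eps-14\eps^2)^2}{(1-\eps)(2+\eps)}=-149+112\eps-196\eps^2+\frac{16}{3(1-\eps)}+\frac{1369}{3(2+\eps)}
\]
and the inequalities
\[
\frac1{1-\eps}\le1+\eps+\frac{\xi^2\tau^2}{1-\tau},\qquad\frac1{2+\eps}\le\frac12-\frac{2\eps}9+\frac{\eps^2}{18}.
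\]
They give
\[
8\av\Theta\le\tfrac{169}2+\big(\tfrac{196}3+\tfrac{28}9-\tfrac{9583}{162}\big)\xi+\big(-\tfrac{147}2+\tfrac{28}3+\tfrac{1369}{144}\big)\xi^2\le84.5+9.3\,\xi-54.65\,\xi^2 .
\]
Combining this with \eqref{eq:split} and \eqref{eq:avY}, and using $3\xi\le1+\frac94\xi^2$, we obtain
\[
\av{\frac{(Y-1)^2}{2\gamma_0}}\le13.57+3\xi-11.58\,\xi^2\le14.57-9.33\,\xi^2 .
\]
Finally, $9.33\,\xi^2+2\xi^{-2}\ge2\sqrt{18.66}>8.63$. So the average is at most $6+2\xi^{-2}-0.06=2(4+s)-0.06$. Since $4\pi\rho/(6\kappa^2)=1/(2(4+s))$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
We check \eqref{eq:crit} for $n<5$ close to $5$. All constants below are independent of $n$. As $n\to5$, the functions $\psi$ and $\kappa^2$ converge in $C^1$ on bounded intervals to those of the Plummer sphere.

\medskip
\noindent\textbf{Uniform bounds.}
We use the Pohozaev identity
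\[
\partial_r\Big(\frac{r^2}2\,\partial_r\psi\,\partial_r(r\psi)+\frac{3r^3\psi^{n+1}}{n+1}\Big)=\Big(\frac9{n+1}-\frac32\Big)r^2\psi^{n+1}\ge0\qquad(r<R).
\]
Since $M(r)=-r^2\partial_r\psi$, it implies that $\chi=r\psi$ satisfies $-\partial_r(\chi^{-n})\le6r^{2-n}/M(r)$. For $n$ close to $5$ we have $\chi<1$ and $M(r)>\frac12$ at $r=7$. Integrating from there gives $\chi^{-n}\ge1-8\cdot7^{-3/2}>\frac12$ for $7\le r<R$. Hence
\[
\psi_+\le C(1+s)^{-1/2},\qquad\Omega^2\asymp\kappa^2\asymp(1+s)^{-3/2}.
\]
The identity
\[
-s(\kappa^2)'=\tfrac{3n}2\,\psi_+^{n-1}s\,\Omega^2+\tfrac12(3\Omega^2-4\pi\rho)
\]
shows that $\alpha(s)\to3/2$ as $s\to\infty$, uniformly in $n$. Together with the local convergence, this makes \eqref{eq:alpha} uniform. By Lemma~\ref{lem:gamma}, $\gamma\asymp\min(b,1)$ uniformly.

Differentiating $E=W[a,b]$ shows that $XE$ is the divided difference of $s^2U'$ at $a,b$. So it is the average of $s\kappa^2/4$ over $[a,b]$, and $XE\le C(1+b)^{-1/2}$. Also, $1-\tau\le E\le W'(b)\le Cb$. For an orbit through $s$ we conclude that
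\begin{equation}\label{eq:unif}
|\beta|\le C+\frac{C}{\tau\,\psi(s)\,(1+s)^{1/2}},\qquad C\ge\gamma_0\ge c\max\big(1-\tau,\min(s,1)\big).
\end{equation}

\medskip
\noindent\textbf{Large radii.}
For $1\le s<R^2$, \eqref{eq:law} and \eqref{eq:unif} give
\[
\Lambda_n(s)\le C\psi^n(1+s)^{3/2}\Big(1+\frac1{(1+s)\psi^2}\Big)\le C(1+s)^{-3/4}.
\]
So there is $s_1$, independent of $n$, such that $\Lambda_n(s)<1$ for $s\ge s_1$.

\medskip
\noindent\textbf{Bounded radii.}
Let $n_i\to5$, and let $s_i\in(0,s_1]$ converge. For fixed $\tau\in(0,1)$ and $0<|\mu|<1$, the energy and angular momentum of the orbit through $s_i$ converge, and the limiting energy is less than $1$. The turning points are simple zeros of the concave function in \eqref{eq:motion}, so they converge as well. (If $s_i\to0$, the limit has $a=0<b$.) Hence $\beta$ and $\gamma_0$ converge, and the limits are the same as for the constant sequence $n=5$.

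By \eqref{eq:unif}, the integrand defining $\Lambda$, including the density \eqref{eq:law}, is at most $C\tau^{k-3}(1-\tau)^{1/2}\le C$. By dominated convergence, $\Lambda_{n_i}(s_i)-\Lambda_5(s_i)\to0$. Thus $\Lambda_n\to\Lambda_5$ uniformly on $(0,s_1]$. Proposition~\ref{prop:Plummer} gives \eqref{eq:crit} for $n$ close to $5$, and Theorem~\ref{thm:crit} applies.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
Let $A=\xi(a)$ and $B=\xi(b)$, so that $0<B<A<1$. In this proof, $c$ is not a generic constant. Set
\[
p=AB,\qquad c=\frac{A+B}{1+p},\qquad z=cA,\qquad w=cB,\qquad m=zw=c^2p,\qquad d=1-z .
\]
Then $z+w=c^2+m$, and $1-c^2=d(1-w)$.

\medskip
\noindent\textbf{Explicit formulas.}
By \eqref{eq:motion}, $P^2/8=-\eps s+s\xi-\ell$. This is $-\eps\xi$ times a monic cubic in $1/\xi$, whose roots have sum $1/\eps$ and product $-1/\eps$. Two of the roots are $1/A$ and $1/B$. It follows that the third is $-c$, and that
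\[
\eps=\frac pc,\qquad\nu^2=\frac{8\eps p\,\xi^2(1+c\xi)}{(\xi+A)(\xi+B)} .
\]
We have $2X\xi=-\xi(1-\xi^2)$, and likewise for $A$ and $B$. Therefore
\begin{gather*}
-2X\log p=2-A^2-B^2,\qquad -2X\log(\xi+A)=1-\xi^2+\xi A-A^2,\\
-2X\log c=(1+p)(1-c^2),\qquad -2X\log\eps=(1+p)(1-m).
\end{gather*}
Put $\zeta=c\xi\in[w,z]$. Using $1-\xi^2=(1+p)(1-\zeta)+(A-\xi)(\xi-B)$, we find
\[
4\gamma=2+(1+p)\Big(1-m-\zeta+\frac{\zeta(2-c^2-\zeta)}{1+\zeta}\Big)+\frac{\zeta(A-\xi)(\xi-B)}{1+\zeta}.
\]
The last term is nonnegative and vanishes at the turning points. The rest is concave in $\zeta$. Hence $\gamma_0=\min(\gamma_a,\gamma_b)$.

At the turning points, $\zeta^2-(c^2+m)\zeta+m=0$. We use this relation to eliminate $c^2\zeta$, and we note that $(1+p)m=\eps c^3+\eps^2c^4$. The result is
\[
2\gamma_a=\alpha_0+N+S(z),\qquad2\gamma_b=\alpha_0+N+S(w),
\]
where
\[
2N=\eps(1-c^3)+\eps^2(1-c^4),\qquad2S(\zeta)=F(\zeta,m),\qquad F(\zeta,\eta)=\frac{(1+p)(1-\zeta)(1+3\zeta-\eta)}{1+\zeta}.
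\]
Since $|\phi'|$ is proportional to $\eps^{5/2}$, the remaining term in $\beta$ is
\[
\tfrac54(1+p)(1-m)=\tfrac54(1-\eps^2)+\tfrac54N_1,\qquad N_1:=p(1-c^2)+\eps^2(1-c^4).
\]
In particular, $\beta$ is bounded. With $S_0(e)=\frac12(1-e)(1+2e)$, we arrive at
\begin{equation}\label{eq:betadiff}
\beta-\beta_0=S(z)+\big(S(w)-S_0(\eps)\big)+2N+\tfrac54N_1 .
\end{equation}

\medskip
\noindent\textbf{Elementary inequalities.}
We have $A\le c\le1$. This gives $p\le\eps\le B\le c$ and $\eps^2\le p\le w\le z$. Using $1-c^2=d(1-w)$, we obtain
\begin{gather*}
w-p=dp\,\frac wz\le dp,\qquad p-m=dp(1-w)\le dp(1-p)\le\frac d4,\\
\eps-p=\frac{d\eps(1-w)}{1+c}\le d\eps(1-\eps)\le\frac d4,\qquad\eps-p=\eps(1-c)\le2N,\\
0\le N_1\le2N,\qquad N_1\le3p(1-c^2)\le3dp(1-p).
\end{gather*}

Now observe that $F(p,p)=2S_0(p)$ and that $0\le F(w,m)-F(w,p)\le p-m$. The derivative
\[
\partial_\zeta F(\zeta,p)=(1+p)\Big(-3+\frac{4+2p}{(1+\zeta)^2}\Big)
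\]
lies in $[-3,1]$ for $p\le\zeta\le1$, and $2S_0'$ lies in $[-3,1]$ on $[0,1]$. We compare both $S(w)$ and $S_0(\eps)$ with $S_0(p)$. With $D=(1+p)d$, this gives
\begin{equation}\label{eq:Sw}
-3dp-2N\le2S(w)-2S_0(\eps)\le dp+\tfrac d4+\tfrac{3d}4=D .
\end{equation}

For $\zeta\in\{z,w\}$ we have $m\le\zeta$, so $2S(\zeta)\ge(1+p)(1-\zeta)(1+\zeta/2)$. The right-hand side is decreasing in $\zeta$. Thus
\begin{equation}\label{eq:Sz}
\tfrac14D(2+z)\le S(z)\le D,\qquad2\gamma_0-\alpha_0\ge N+\tfrac14D(2+z).
\end{equation}

\medskip
\noindent\textbf{Conclusion.}
By \eqref{eq:betadiff}, \eqref{eq:Sw} and \eqref{eq:Sz},
\[
\beta-\beta_0\ge\tfrac d4\big((1+p)(2+p)-6p\big)=\tfrac d4(1-p)(2-p)\ge0 .
\]
For the upper bound, we use $\frac34N_1\le\frac32N$ and
\[
\tfrac12N_1\le\tfrac32dp(1-p)\le d\big(\tfrac14+\tfrac p2\big)\le D\big(\tfrac14+\tfrac z2\big).
\]
This gives
\[
\beta-\beta_0\le\tfrac32D+\tfrac72N+\tfrac12N_1\le\tfrac72N+D\big(\tfrac74+\tfrac z2\big)\le\tfrac72(2\gamma_0-\alpha_0).\qedhere
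\]
\end{proof}

\end{document}
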